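# Derivation of the fractional Euler-alignment system from Cucker–Smale particles for the full range of singular weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cucker–Smale particle system with weight $|x|^{-\alpha}$ converges to the pressureless Euler-alignment system for as long as the latter has a regular solution. The result holds in every dimension $d$ and for every $0<\alpha<d+2$, without cutoff and with an algebraic rate. It also gives weak–strong uniqueness. For $\alpha\ge d+1$, convergence holds even when the initial velocities are not monokinetic. The main tool is a trilinear estimate for the alignment force that holds for arbitrary measures.

## 1. Introduction

Consider the particle system
$$\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}\big[\phi(x_i-x_j)(v_j-v_i)+G(x_i-x_j)\big],\tag{1}$$
where $\phi(x)\sim|x|^{-\alpha}$ near $0$. The Cucker–Smale model is the case $G=0$. The expected macroscopic limit is
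$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=\mathrm{p.v.}\!\int\Lambda(x,y)\rho(y)\,dy,\tag{2}$$
$$\Lambda(x,y)=\phi(x-y)\big(u(y)-u(x)\big)+G(x-y).$$

For $d<\alpha<d+2$ and $G=0$, this is the fractional Euler-alignment system, whose viscosity has order $\alpha-d$. On the torus, smooth data without vacuum give local smooth solutions [Sh], and global ones when $d=1$ [DKRT, ST]. For $\alpha\ge d+2$ the integral in (2) diverges for general smooth data. The rigorous derivation of this system is listed as mostly open in the survey [MMPZ, §5].

### Previous results

* **Lipschitz weights.** Kang and Vasseur [KV] derived pressureless Euler from a kinetic equation with strong local alignment. Figalli and Kang [FK] included the Cucker–Smale force, and Carrillo and Choi [CC] passed directly from particles to (2). Weak–strong uniqueness for measure-valued solutions is proved in [GRSW], also for $\phi\in W^{1,\infty}$.
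* **Weak singularities.** Kinetic mean-field limits are known for $\alpha<1/2$ [MP], and for $\alpha<1$ when $d=1$ [CZ]. Sticky-particle limits are known for $d=1$ and locally integrable $\phi$ [LT]. Systems with pressure have been derived from collisional kinetic equations for $\alpha\le1$ [CK] and for $\alpha<\min(2,1+d/2)$ [CH].
* **Strong singularities, $\alpha\ge d$.** Fabisiak and Peszek [FP] proved subsequential convergence to a weak solution for $d=1$ and $1\le\alpha<2$. They also treated $\alpha=2$, $d\le2$, assuming that the limit has no atoms. Choi, Fabisiak and Peszek [CFP] reached higher dimensions by changing to a nonlinear velocity coupling. For the linear model they identify adequate control of $\iint|x-y|^{2-\alpha}d\rho\,d\rho$ as the open difficulty.

### What is new

To my knowledge, no derivation of the fractional system from (1) was known for $d\ge2$, or for $\alpha>2$ in any dimension. We prove:

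1. a quantitative mean-field limit for all $d\ge1$ and $0<\alpha<d+2$;
2. weak–strong uniqueness in the same range, with no pointwise bound on the density of the weak solution;
3. convergence from non-monokinetic data for $d+1\le\alpha<d+2$.

Vacuum is allowed throughout. The first two results also allow attractive or repulsive Newtonian forces when $\alpha\ge d$. Unlike the compactness results [FP, CFP], ours apply only during the lifespan of a regular solution.

### Method

We follow the idea of [KV]. The kinetic energy serves as a relative entropy although it gives no control of the density. The density is then recovered from the velocity error through the continuity equation.

For singular weights, we carry out this recovery at every spatial scale and pay for it with the alignment dissipation. The resulting density functional is a positive multiscale version of the modulated Riesz energy of Duerinckx and Serfaty [Se], with exponent $\alpha-2$. Related multiscale functionals appear in [HRS, NS]. The observation that dissipation controls $\sum|x_i-x_j|^{2-\alpha}$ goes back to [CCMP].

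The difficulty is that the dissipation is weighted by the unknown measure, which may have holes and clusters. Proposition 4 handles this with a stopping-time argument and a cutoff with one vanishing moment.

## 2. Results

Let $\Omega=\mathbb R^d$ or $(\mathbb R/L\mathbb Z)^d$. By rescaling we take $L\ge100$, so that all balls used below are Euclidean.

**Kernels.** We assume that $\phi\ge0$ is even, that $G$ is odd, and that both are bounded and Lipschitz outside every neighbourhood of $0$. Near $0$,
$$\phi(x)=\kappa_0|x|^{-\alpha}+\text{Lipschitz},\qquad G(x)=\kappa\,x|x|^{-\lambda}+\text{Lipschitz},$$
where $\kappa_0>0$, $\kappa\in\mathbb R$ and $0<\lambda\le\alpha<d+2$. Put
$$\gamma=d+2-\alpha>0,\qquad n=\lfloor\gamma/2\rfloor+1 .$$

**Regular solutions.** A pair $(\rho,u)$ is a *regular solution* on $[0,T]$ if $u\in C_b^1([0,T]\times\Omega)$, the probability density $\rho_t$ is transported by the flow of $u$, the velocity equation in (2) holds on all of $\Omega$, and
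$$\sup_t\big(\|\sqrt{\rho_t}\|_{W^{1,\infty}}+\|u_t\|_{W^{\max(2,n),\infty}}\big)<\infty .$$
The condition on $\sqrt\rho$ holds for every nonnegative $\rho\in W^{2,\infty}$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\Omega,\phi,G,T$ and the norms of $(\rho,u)$ just listed.

**Dissipative solutions.** Let $(f_t)_{t\in[0,T]}$ be a Borel family of probability measures on $\Omega\times\mathbb R^d$, with spatial marginals $\mu_t$ and $\sup_t\int|v|^2df_t<\infty$. Pair integrals always exclude the spatial diagonal. Set
$$\Gamma=\phi(x-x')(v'-v)+G(x-x'),\qquad \mathcal D=\iint\phi(x-x')|v-v'|^2\,df\,df'.$$
We call $f$ a *dissipative solution* if $\mathcal D\in L^1(0,T)$ and, for all scalar $\psi$ and vector-valued $\Psi$ in $C^1_b([0,T]\times\Omega)$,
$$\Big[\int\psi\,d\mu\Big]_0^t=\int_0^t\!\!\int(\partial_s+v\cdot\nabla)\psi\,df\,ds,\tag{3}$$
$$\Big[\int v\cdot\Psi\,df\Big]_0^t=\int_0^t\Big(\int v\cdot(\partial_s+v\cdot\nabla)\Psi\,df+\frac12\iint(\Psi(x)-\Psi(x'))\cdot\Gamma\,df\,df'\Big)ds,\tag{4}$$
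$$\Big[\int|v|^2df\Big]_0^t\le\int_0^t\!\!\iint(v-v')\cdot\Gamma\,df\,df'\,ds.\tag{5}$$
The integrals must converge absolutely. We require (3) for all $t$, and (4), (5) for almost all $t$. The empirical measure of a collision-free solution of (1) satisfies all three for every $t$.

**The functional.** Fix a smooth, radially nonincreasing $K\ge0$ with $\int K=1$ and $\{K>0\}=\{|x|<1\}$. Put $\Phi=K*K$. For kernels, a subscript denotes rescaling: $K_r=r^{-d}K(\cdot/r)$. For measures, it denotes mollification: $\mu_r=K_r*\mu$.

Let $\nu=\mu-\rho$. For $0<\varepsilon\le1/8$ define
$$F_\varepsilon=\int_\varepsilon^1r^\gamma\|\nu_r\|_2^2\,\frac{dr}r+S_\varepsilon(\mu),\qquad S_\varepsilon(\mu)=\int_0^\varepsilon r^\gamma\big(\|\mu_r\|_2^2-\iota\,\Phi_r(0)\big)\frac{dr}r .$$
Here $\iota=1/N$ for $N$ particles and $\iota=0$ otherwise. In both cases
$$\|\mu_r\|_2^2-\iota\,\Phi_r(0)\ge\iint_{x\neq y}\Phi_r(x-y)\,d\mu\,d\mu\ge0.\tag{6}$$
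For particles,
$$S_\varepsilon=\frac1{N^2}\sum_{i\ne j}g_\varepsilon(x_i-x_j),\qquad g_\varepsilon=\int_0^\varepsilon r^\gamma\Phi_r\frac{dr}r .$$
The function $g_\varepsilon$ is supported in $|x|\le2\varepsilon$. Near $0$ it is comparable to $|x|^{2-\alpha}$ if $\alpha>2$, and to $\log(\varepsilon/|x|)$ if $\alpha=2$.

Let $\|\cdot\|_*$ be the bounded-Lipschitz norm on measures. With $\xi=v-u(t,x)$, put
$$E=\int|\xi|^2df,\qquad \mathcal D_u=\iint\phi(x-x')|\xi-\xi'|^2df\,df',\qquad H_\varepsilon=E+F_\varepsilon+\|\nu\|_*^2 .$$
The bounded-Lipschitz distance between $f$ and $\rho(x)\delta_{v=u(x)}$ is $O(E^{1/2}+\|\nu\|_*)$.

**Theorem A (stability).** *Let $d\ge1$ and $0<\alpha<d+2$. Let $(\rho,u)$ be a regular solution and $f$ a dissipative solution on $[0,T]$. For every $\varepsilon\in(0,1/8]$ and almost every $t$,*
$$H_\varepsilon(t)+\int_0^t\mathcal D_u\,ds\le C\big(H_\varepsilon(0)+\varepsilon^{d+2-\alpha}\big).$$
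*The constant is independent of $f$, $N$ and $\varepsilon$. For particles, the estimate holds for every $t$.*

**Corollary 1 (mean-field limit).** *Let $(\rho,u)$ be a regular solution on $[0,T]$.*

*(a) Suppose that $\alpha\ge2$, or that $\alpha\ge1$ and $G=0$. Then (1) with distinct initial positions has a unique collision-free solution on $[0,T]$. In the remaining cases, Theorem A applies to every absolutely continuous solution of (1), with the terms $x_j=x_i$ omitted.*

*(b) Let $N\ge2$, let the $x_i(0)$ be independent with law $\rho_0$, and let $v_i(0)=u_0(x_i(0))$. Then*
$$\mathbb E\sup_{t\le T}\Big(\frac1N\sum_i|v_i-u(t,x_i)|^2+\|\mu_t^N-\rho_t\|_*^2\Big)\lesssim R_N+\mathbb E\|\mu^N_0-\rho_0\|_*^2\longrightarrow0,$$
*where*
$$R_N=\begin{cases}N^{-1},&\alpha<2,\\ N^{-1}\log N,&\alpha=2,\\ N^{-(d+2-\alpha)/d},&\alpha>2.\end{cases}$$
*If $\alpha>d$ and $\rho_0$ has compact support, in particular on the torus, the right side is $O(R_N)$.*

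**Corollary 2 (weak–strong uniqueness).** *If $(\rho,u)$ is a regular solution, then every dissipative solution with $f_0=\rho_0\,\delta_{v=u_0}$ equals $\rho_t\,\delta_{v=u_t}$ for almost every $t\in[0,T]$.*

**Theorem B (non-monokinetic data).** *Let $G=0$ and $d+1\le\alpha<d+2$, and let $(\rho,u)$ be a regular solution on $[0,T]$. Consider particle data with distinct positions and $|v_i(0)|\le V$ uniformly in $N$. Assume that*
$$\|\mu_0^N-\rho_0\|_*+\Big\|\frac1N\sum_iv_i(0)\delta_{x_i(0)}-\rho_0u_0\Big\|_*\to0,\qquad \lim_{\varepsilon\to0}\limsup_{N\to\infty}S_\varepsilon(\mu_0^N)=0.$$
*Then, for every $t_0\in(0,T]$,*
$$\sup_{0\le t\le T}\|\mu^N_t-\rho_t\|_*+\sup_{t_0\le t\le T}\frac1N\sum_i|v_i(t)-u(t,x_i(t))|^2\longrightarrow0 .$$

The hypotheses of Theorem B hold almost surely for independent samples of any law with bounded velocities, spatial density $\rho_0$ and mean velocity $u_0$. For the last hypothesis, use $\mathbb ES_\varepsilon\lesssim\varepsilon^\gamma$ and the strong law for U-statistics.

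On the one-dimensional torus, take $G=0$, the periodized weight with $1<\alpha<3$, and smooth data with $\rho_0>0$. By [DKRT, ST], a regular solution exists for every $T$, so these results hold on every finite time interval.

## 3. What the density functional controls

In Sections 3 and 4 time is fixed, and $\mu$ is any probability measure satisfying (6) with $F_\varepsilon<\infty$. Balls are closed. Write
$$Y=F_\varepsilon+\varepsilon^\gamma .$$
Let $\mathcal C(z,r)$ be the set of $h\in W^{n,\infty}$ supported in $B(z,r)$ with $\|\nabla^jh\|_\infty\le r^{-d-j}$ for $0\le j\le n$. Define
$$a(z,r)=\sup_{h\in\mathcal C(z,r)}\Big|\int h\,d\nu\Big|,\qquad p(z,r)=r^{-d}(\mu+\rho)(B(z,r)),$$
$$P_s=\iint_{0<|x-y|\le2s}|x-y|^{2-\alpha}\,d\mu\,d\mu .$$

**Lemma 3.** *We have $P_1\lesssim1+Y$ and*
$$P_\varepsilon+\int_\varepsilon^1r^\gamma\|a(\cdot,r)\|_2^2\,\frac{dr}r\lesssim Y.$$

*Proof.* Since $\Phi\gtrsim1$ on the unit ball,
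$$s^{2-\alpha}\lesssim\int_s^{2s}r^\gamma\Phi_r(x)\frac{dr}r\qquad\text{for }|x|\le s.\tag{7}$$
Take $s=|x|$. Use (6) for $r<\varepsilon$, and $\|\mu_r\|_2\le\|\nu_r\|_2+\|\rho\|_2$ for $\varepsilon\le r\le1$. This bounds $P_\varepsilon$. It also bounds $P_1$, since pairs at distance at least $1/2$ contribute $O(1)$.

For $r\in[2\varepsilon,4\varepsilon]$ we have $p(\cdot,\varepsilon)\lesssim\nu_r+2\rho_r$. For $r\ge\varepsilon$, the value $p(z,r)$ is bounded by a constant times the average of $p(\cdot,\varepsilon)$ over $B(z,2r)$. Hence
$$\varepsilon^\gamma\|p(\cdot,r)\|_2^2\lesssim Y\qquad(\varepsilon\le r\le2).\tag{8}$$

Choose an even $\psi\in C_c^\infty(B(0,1))$ with integral one and vanishing moments of orders $1,\dots,n-1$. Put $\sigma=\psi_\varepsilon*\nu$, so that $|\sigma|\lesssim p(\cdot,\varepsilon)$. For $r\ge\varepsilon$ and $h\in\mathcal C(z,r)$, Taylor's formula gives
$$\Big|\int h\,d\nu-\int h\sigma\Big|=\Big|\int(h-\psi_\varepsilon*h)\,d\nu\Big|\lesssim(\varepsilon/r)^n\,p(z,2r).$$
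By (8) and $2n>\gamma$, this error contributes $O(Y)$ to the integral in the lemma.

Write $\sigma=(1-r^2\Delta)^n\zeta$. Integration by parts gives
$$\Big|\int h\sigma\Big|\lesssim\sum_{j\le n}r^{j-d}\int_{B(z,r)}|\nabla^j\zeta| .$$
By Plancherel's theorem, with sums over frequencies on the torus, the contribution of this term is at most a constant times
$$\int_0^1r^\gamma\int\langle rk\rangle^{-2n}|\hat\sigma(k)|^2\,dk\,\frac{dr}r\lesssim\int\langle k\rangle^{-\gamma}|\hat\sigma(k)|^2\,dk .$$

Fix $c>0$ such that $|\hat K(k)|\ge1/2$ for $|k|\le2c$. The frequencies $|k|>c/\varepsilon$ contribute $O(\varepsilon^\gamma\|\sigma\|_2^2)=O(Y)$, by (8). For $|k|\le c/\varepsilon$, put $s=\min(1,2c/|k|)\ge2\varepsilon$. Then
$$\langle k\rangle^{-\gamma}\lesssim\int_{s/2}^sr^\gamma|\hat K(rk)|^2\frac{dr}r .$$
Since $|\hat\sigma|\lesssim|\hat\nu|$, these frequencies contribute $O(F_\varepsilon)$. ∎

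## 4. The trilinear estimate

For $w\in L^2(\mu;\mathbb R^d)$ put
$$[w]^2=\int|w|^2d\mu+\iint_{0<|x-y|\le2}\frac{|w(x)-w(y)|^2}{|x-y|^\alpha}\,d\mu\,d\mu .$$
For an antisymmetric vector kernel $k$ define
$$\mathcal B(k)=\frac12\iint(w(x)-w(y))\cdot k(x,y)\,d\mu\,d\mu-\int w(x)\cdot\Big(\mathrm{p.v.}\!\int k(x,y)\rho(y)\,dy\Big)d\mu(x).$$
For bounded $k$, this equals $\iint w(x)\cdot k(x,y)\,d\nu(y)\,d\mu(x)$.

Call a family $(k_r)_{0<r\le1}$ *admissible* if
$$k_r(x,y)=\int\big[K_r(z-x)\,b_r(z,y)-b_r(z,x)\,K_r(z-y)\big]dz,$$
$$b_r(z,y)=rM(z)(\nabla Q_r)(z-y)+r\,\tilde b_r(z,y).\tag{9}$$
Here $M\in W^{1,\infty}$ is a matrix field, $Q$ is smooth and supported in $B(0,1)$, and the components of $\tilde b_r(z,\cdot)$ lie in a fixed multiple of $\mathcal C(z,r)$. We use two examples.

* The family $k_r^{(1)}=r^{-1}\Phi_r(x-y)(u(y)-u(x))$ arises from $b_r=r^{-1}K_r(z-y)(u(y)-u(z))$. Taylor's formula gives (9) with $M_{ij}=\partial_ju_i$ and $\nabla Q=-xK$.
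* The family $k_r^{(2)}=2r\nabla\Phi_r(x-y)$ arises from $M=\mathrm{Id}$, $Q=K$ and $\tilde b_r=0$.

**Proposition 4.** *For an admissible family and a fixed $\beta\ge\gamma$,*
$$\int_0^\varepsilon r^{\beta-1}|\mathcal B(k_r)|\frac{dr}r+\Big|\int_\varepsilon^1r^{\beta-1}\mathcal B(k_r)\frac{dr}r\Big|\lesssim[w]\,Y^{1/2},$$
*uniformly in $\mu$, $w$ and $\varepsilon$.*

*Proof.* We derive two expansions of the integrand. The first holds everywhere. The second is sharper, but holds only where $\mu$ is comparable to $\rho$ at the scale considered. We then glue them along a stopping scale.

All of the following are functions of $(z,r)$, with $B=B(z,r)$:
$$J=K_r*(w\mu),\quad J^Q=Q_r*(w\mu),\quad \nu^Q=Q_r*\nu,\quad b^\nu=\int b_r(z,y)\,d\nu(y).$$
Define $\mu^Q,\rho^Q,b^\mu,b^\rho$ in the same way. Note that $|\nu_r|+|\nu^Q|\lesssim a$. We have $\mathcal B(k_r)=\int I\,dz$, where
$$I=J\cdot b^\nu-\nu_r\int w(x)\cdot b_r(z,x)\,d\mu(x).\tag{10}$$

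Introduce the local energy $e\ge0$ by
$$e^2=r^{-2d}\iint_{B\times B}|w(x)-w(y)|^2d\mu\,d\mu+r^{2-d}\int_B|w|^2d\mu .$$
Since $\gamma-2-d=-\alpha$, Fubini's theorem gives
$$\int_0^1r^{\gamma-2}\|e(\cdot,r)\|_2^2\,\frac{dr}r\lesssim[w]^2.\tag{11}$$

Finally, put
$$\omega=\rho_r+r^2,\qquad \chi=r^{-d}\int_B\sqrt\rho,\qquad m=r^{-d}\int_B|w|\,d\mu .$$
Because $\sqrt\rho$ is bounded and Lipschitz, for $y\in B$ and $r\le2$ we have
$$\omega\approx\rho(y)+r^2,\qquad|\rho(y)-\rho(z)|\lesssim r\omega^{1/2}.\tag{12}$$
From $\rho+|\nabla\rho|\lesssim\sqrt\rho$, formula (9) and Cauchy–Schwarz, we also obtain
$$\rho_r+|\nabla\rho_r|+r^{-1}|b^\rho|\lesssim\chi\lesssim\min(1,p^{1/2},\omega^{1/2}),\qquad rm\le p^{1/2}e.\tag{13}$$

**Step 1: the first expansion, and the scales below $\varepsilon$.** Substitute $\nu=\mu-\rho$ in (10). By antisymmetry, the part coming from $\mu$ is
$$I^\mu=\frac12\iint(w(x)-w(y))\cdot\big[K_r(z-x)b_r(z,y)-b_r(z,x)K_r(z-y)\big]d\mu\,d\mu .$$
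The bracket is supported in $B\times B$. It vanishes for $x=y$, so it is $O(r^{-2d-1}|x-y|)$. In particular $|I^\mu|\lesssim ep$. By (9) and (13),
$$I=I^\mu+r\rho_r\,M:\nabla J^Q+O(r\chi m),\tag{14}$$
where $M:\nabla J^Q=\sum M_{ij}\partial_jJ^Q_i$. Since $r\chi m\lesssim ep$, it follows that
$$I=r\rho_r\,M:\nabla J^Q+O(ep).\tag{15}$$

Integrate (14) in $z$, integrating the middle term by parts. Since $|J^Q|\lesssim m$, this gives
$$|\mathcal B(k_r)|\lesssim r^{-d-1}\iint_{|x-y|\le2r}|w(x)-w(y)|\,|x-y|\,d\mu\,d\mu+r\|w\|_{L^1(\mu)} .$$
Therefore
$$\int_0^\varepsilon r^{\beta-1}|\mathcal B(k_r)|\frac{dr}r\lesssim\iint_{|x-y|\le2\varepsilon}\frac{|w(x)-w(y)|}{|x-y|^{\alpha-1}}\,d\mu\,d\mu+\varepsilon^\gamma[w]\le[w]\big(P_\varepsilon^{1/2}+\varepsilon^\gamma\big).$$
By Lemma 3, this is $O([w]Y^{1/2})$. From now on $r\ge\varepsilon$.

**Step 2: the stopping scale.** Call $(z,r)$ *bad* if $\varepsilon\le r\le1/8$ and $|\nu_r(z)|>\omega(z,r)/2$. Define
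$$\ell(z)=\sup\Big(\{\varepsilon\}\cup\{s-|z-z'|:(z',s)\text{ is bad}\}\Big),\qquad U=\{\ell>\varepsilon\}.$$
The function $\ell$ is $1$-Lipschitz, $\varepsilon\le\ell\le1/8$, and $\nabla\ell=0$ almost everywhere outside $U$.

If $r>\ell(z)$, then $(z,r)$ is not bad. Hence $\mu_r+r^2=\omega+\nu_r\approx\omega$ for $\ell(z)<r\le1/8$. The same comparison is automatic for $1/8<r\le2$. Since $p\lesssim\mu_{2r}+\rho_{2r}$, we obtain
$$\mu_r+r^2\approx\omega,\qquad p\lesssim\omega\qquad\text{for }\ell(z)<r\le1.\tag{16}$$

We claim that the weight $q=a+\mathbf 1_{\{r\le4\ell\}}(p+\mathbf 1_U\,\omega)$ satisfies
$$\int_\varepsilon^1r^\gamma\|q(\cdot,r)\|_2^2\,\frac{dr}r\lesssim Y.\tag{17}$$

Let $z\in U$, and choose a bad $(z',s)$ with $s-|z-z'|>\ell(z)/2$. For $r\in[2s,4s]$, the function $K_s(z'-\cdot)$ lies in a fixed multiple of $\mathcal C(z,r)$. Thus, by (12),
$$a(z,r)\gtrsim|\nu_s(z')|\gtrsim\rho(z)+s^2\gtrsim\omega(z,\ell(z)).$$
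Integrating over these $r$ gives
$$\ell(z)^\gamma\,\omega(z,\ell(z))^2\lesssim\int_\varepsilon^1r^\gamma a(z,r)^2\frac{dr}r\qquad(z\in U).\tag{18}$$

For $r\le4\ell$ we have $2r\le1$ and $p\lesssim|\nu_{2r}|+\rho_{2r}$. The terms $a$ and $|\nu_{2r}|$ contribute $O(Y)$ to (17). On $U$ we have $\rho_{2r}+\omega\lesssim\omega(z,\ell(z))$, so (18) and Lemma 3 apply. Outside $U$ we have $r\le4\varepsilon$, so $\rho_{2r}$ contributes $O(\varepsilon^\gamma)$. This proves (17).

By (11), (17) and $\beta\ge\gamma$,
$$\int_\varepsilon^1r^{\beta-1}\int eq\,dz\,\frac{dr}r\lesssim[w]\,Y^{1/2}.\tag{19}$$
Errors of size $O(eq)$ are therefore acceptable.

**Step 3: the second expansion.** In this step $\ell(z)<r\le1$. Define the regularized average
$$W=\frac{J}{\mu_r+r^2}.$$
We claim that
$$r\omega^{1/2}|W|+r^{-d}\int_B|w-W|\,d\mu+r\omega\big(|\nabla_zW|+|\partial_rW|\big)\lesssim e.\tag{20}$$

The first bound follows from $|J|\lesssim m$, (13) and (16). For the second, write
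$$(\mu_r+r^2)(w(x)-W)=\int K_r(z-y)(w(x)-w(y))\,d\mu(y)+r^2w(x).$$
Using $p\lesssim\omega$ and $r\le\omega^{1/2}$, we get
$$r^{-d}\int_B|w-W|\,d\mu\lesssim\omega^{-1}(pe+r^2m)\lesssim e.$$
For the third, let $\partial$ be a derivative in $z$ or $r$. Then
$$(\mu_r+r^2)\,\partial W=\int\partial K_r(z-x)\,(w(x)-W)\,d\mu(x)-W\,\partial(r^2).$$
The right side is $O(e/r+r|W|)=O(e/r)$. This proves (20).

Insert $J=(\omega+\nu_r)W$ and $b^\mu=b^\nu+b^\rho$ into (10). This gives the identity
$$I=W\cdot(\omega b^\nu-\nu_rb^\rho)-\nu_r\int(w(x)-W)\cdot b_r(z,x)\,d\mu(x).$$
By (9), $b^\nu=rM\nabla\nu^Q+O(ra)$. Hence (13) and (20) yield
$$I=r\omega\,W\cdot M\nabla\nu^Q+O(ea).\tag{21}$$

**Step 4: gluing.** Choose a smooth function $\Theta$ with
$$\Theta=1\text{ on }[0,2],\qquad\Theta=0\text{ on }[4,\infty),\qquad\int_2^4s^\beta\,\Theta'(s)\,ds=0.\tag{22}$$
It exists because $1$ and $s^\beta$ are linearly independent on $(2,4)$. It is not monotone.

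Put $\theta(z,r)=\Theta(r/\ell(z))$. Then $r|\nabla\theta|\lesssim1$, and $\nabla\theta=0$ almost everywhere outside
$$Z=\{(z,r):z\in U,\ 2\ell(z)\le r\le4\ell(z)\}.$$

Use (15) for $\theta I$ and (21) for $(1-\theta)I$, and integrate by parts in $z$. Derivatives falling on $\rho_rM$ produce $O(|\theta|r\chi m)=O(eq)$. Derivatives falling on $\omega$, $W$ or $M$ in the second expansion produce $O(ea)$, by (13) and (20). There are no terms at infinity, since $J^Q,\nu^Q\in W^{1,1}$ and the other factors are bounded and Lipschitz for fixed $r$. Therefore
$$\mathcal B(k_r)=\int\big(\omega\nu^QW-\rho_rJ^Q\big)\cdot M\,r\nabla\theta\,dz+O\Big(\int eq\,dz\Big).$$

On $Z$, estimate (20) gives $J^Q=\mu^QW+O(e)$. Put $c_Q=\int Q$. By (12) and (16),
$$\omega\nu^Q-\rho_r\mu^Q=r^2\nu^Q-\rho_r\rho^Q=-c_Q\,\rho(z)^2+O(r\omega^{3/2}).$$
Hence $\omega\nu^QW-\rho_rJ^Q=-c_Q\rho(z)^2W+O(\omega e)$ on $Z$. Since $\omega\le q$ there,
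$$\mathcal B(k_r)=-c_Q\int_U\rho(z)^2\,W\cdot M\,r\nabla\theta\,dz+O\Big(\int eq\,dz\Big).\tag{23}$$

**Step 5: cancellation across scales.** Fix $z\in U$ at which $\ell$ is differentiable. Since $[2\ell,4\ell]\subset[\varepsilon,1]$, the moment condition (22) gives
$$\int_\varepsilon^1r^{\beta-1}\,r\nabla\theta\,\frac{dr}r=-\ell^{\beta-1}\nabla\ell\int_2^4s^\beta\Theta'(s)\,ds=0 .$$
After integrating (23) against $r^{\beta-1}dr/r$, we may therefore replace $W(z,r)$ by $W(z,r)-W(z,2\ell)$. By the bound on $\partial_rW$ in (20), for $r\in[2\ell,4\ell]$,
$$\rho(z)^2\,|W(z,r)-W(z,2\ell)|\lesssim\int_{2\ell}^{4\ell}\omega(z,s)\,e(z,s)\frac{ds}s .$$
So the integrated main term of (23) is also bounded by a constant times the left side of (19). This completes the proof. ∎

## 5. Proof of Theorem A and its corollaries

Let $\bar v_t(x)$ be the conditional mean of $v$ given $x$ under $f_t$, and put $w=\bar v-u$. Since $|x|^{-\alpha}\lesssim1+\phi(x)$, Jensen's inequality gives
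$$[w]^2\lesssim E+\mathcal D_u,\qquad[\bar v]^2\lesssim\int|v|^2df+\mathcal D.\tag{24}$$
We may assume $S_\varepsilon(\mu_0)<\infty$.

### Recovering the density

**Lemma 5.** *The function $Y$ is bounded on $[0,T]$, and*
$$Y(t)\le Y(0)+C\int_0^t\big(Y+[w]Y^{1/2}\big)ds,\tag{25}$$
$$\|\nu_t\|_*\lesssim\|\nu_0\|_*+\int_0^tE^{1/2}ds.\tag{26}$$

*Proof.* By (3),
$$\partial_t\nu+\operatorname{div}(u\nu)=-\operatorname{div}(w\mu).\tag{27}$$
As in [KV], test this with the solution of $\partial_s\psi+u\cdot\nabla\psi=0$ having prescribed smooth data at time $t$. Its $W^{1,\infty}$ norm grows by at most a constant factor. This gives (26).

*Small scales.* For $0<\delta<\varepsilon$, let $S^\delta$ and $g^\delta$ denote $S_\varepsilon$ and $g_\varepsilon$ with the $r$-integral restricted to $[\delta,\varepsilon]$. The kernel $g^\delta$ is smooth, so (3) gives
$$\frac{d}{dt}S^\delta=\iint\nabla g^\delta(x-y)\cdot(\bar v(x)-\bar v(y))\,d\mu\,d\mu .$$
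From $|\nabla\Phi_r(x)|\lesssim|x|r^{-d-2}\mathbf 1_{|x|\le2r}$ we get
$$|\nabla g^\delta(x)|\lesssim|x|(|x|+\delta)^{-\alpha}\mathbf 1_{|x|\le2\varepsilon}.$$
Cauchy–Schwarz, (6), and (7) with $s=|x|+\delta$ now yield
$$\Big|\frac d{dt}S^\delta\Big|\le C_\varepsilon[\bar v](1+S^\delta)^{1/2}.$$
By (24), $[\bar v]\in L^2(0,T)$. Hence $S^\delta$ is bounded uniformly in $t$ and $\delta$, and $Y$ is bounded by monotone convergence.

Writing $\bar v=u+w$ in the same formula and using Lemma 3 gives a bound uniform in $\varepsilon$ and $\delta$:
$$\Big|\frac d{dt}S^\delta\Big|\lesssim P_\varepsilon+[w]P_\varepsilon^{1/2}\lesssim Y+[w]Y^{1/2}.\tag{28}$$

*Large scales.* By (27),
$$\frac d{dt}\|\nu_r\|_2^2=-2\int\nu_r\operatorname{div}K_r*(u\nu)\,dz+r^{-1}\mathcal B(k_r^{(2)}).$$
Moreover,
$$\operatorname{div}K_r*(u\nu)(z)=u(z)\cdot\nabla\nu_r(z)+\int\nabla K_r(z-y)\cdot(u(y)-u(z))\,d\nu(y).$$
The last integrand lies in a fixed multiple of $\mathcal C(z,r)$, so the integral is $O(a)$. Also $-2\int\nu_r\,u\cdot\nabla\nu_r=\int\nu_r^2\operatorname{div}u$. Thus
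$$\frac d{dt}\|\nu_r\|_2^2=r^{-1}\mathcal B(k_r^{(2)})+O\big(\|a(\cdot,r)\|_2^2\big).$$
Integrate against $r^\gamma dr/r$ on $[\varepsilon,1]$, and apply Lemma 3 and Proposition 4 with $\beta=\gamma$. Add (28), integrate in time and let $\delta\to0$. This gives (25). ∎

Since $\mathcal D_u\lesssim\mathcal D+1+P_1$, Lemmas 3 and 5 also show that $\mathcal D_u\in L^1(0,T)$.

### The relative kinetic energy

Take (5), subtract twice (4) with $\Psi=u$, and add (3) with $\psi=|u|^2$. For almost every $t$,
$$E(t)-E(0)\le\int_0^t\Big(-2\int\xi\cdot(\partial_s+v\cdot\nabla)u\,df+\iint(\xi-\xi')\cdot\Gamma\,df\,df'\Big)ds .$$
By (2), $(\partial_s+v\cdot\nabla)u=(\xi\cdot\nabla)u+\mathrm{p.v.}\int\Lambda\rho\,dy$. Also $\Gamma=\phi\,(\xi'-\xi)+\Lambda$. In the terms linear in $\xi$, we may replace $\xi$ by its conditional mean $w$. Therefore
$$E(t)+\int_0^t\mathcal D_u\,ds\le E(0)+\int_0^t\big(CE+2\mathcal B(\Lambda)\big)ds.\tag{29}$$

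Put $\beta=d+2-\lambda\ge\gamma$. Since $\Phi$ is radial and nonincreasing, scaling gives
$$\int_0^\infty r^{\gamma-2}\Phi_r(x)\frac{dr}r=c|x|^{-\alpha},\qquad\int_0^\infty r^\beta\nabla\Phi_r(x)\frac{dr}r=-c'x|x|^{-\lambda}$$
on $\mathbb R^d$, with $c,c'>0$. The parts of these integrals over $r\ge1$ are smooth. By our assumptions on the kernels, it follows that on $\Omega$
$$\phi=c_1\int_0^1r^{\gamma-2}\Phi_r\frac{dr}r+\phi^\flat,\qquad G=2c_2\int_0^1r^\beta\nabla\Phi_r\frac{dr}r+G^\flat,\tag{30}$$
with $\phi^\flat,G^\flat\in W^{1,\infty}(\Omega)$. Let $\Lambda^\flat$ be the corresponding part of $\Lambda$. Then
$$\mathcal B(\Lambda)=c_1\int_0^1r^{\gamma-1}\mathcal B(k_r^{(1)})\frac{dr}r+c_2\int_0^1r^{\beta-1}\mathcal B(k_r^{(2)})\frac{dr}r+\mathcal B(\Lambda^\flat).$$

To justify this interchange, note that the singular $\mu\otimes\mu$ integrals converge absolutely, with bound $C[w]P_1^{1/2}$. For the principal values, the leading part of $k_r^{(i)}$ is odd in $y-x$. Hence
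$$\Big|\int_{|x-y|>\delta}k_r^{(i)}(x,y)\rho(y)\,dy\Big|\lesssim r$$
uniformly in $x$ and $\delta$, and dominated convergence applies.

The functions $\Lambda^\flat(x,\cdot)$ are uniformly bounded in $W^{1,\infty}$. Proposition 4 therefore gives
$$|\mathcal B(\Lambda)|\lesssim[w]Y^{1/2}+E^{1/2}\|\nu\|_* .$$
Add (29), (25) and the square of (26). By (24) and Young's inequality,
$$C[w]Y^{1/2}\le\tfrac12\mathcal D_u+C'(E+Y).$$
We obtain
$$H_\varepsilon(t)+\varepsilon^\gamma+\frac12\int_0^t\mathcal D_u\,ds\le C\big(H_\varepsilon(0)+\varepsilon^\gamma\big)+C\int_0^t\big(H_\varepsilon+\varepsilon^\gamma\big)ds .$$
Gronwall's lemma proves Theorem A. ∎

### Proof of Corollary 1

(a) If $\alpha\ge2$, then $g_\varepsilon(x)\to\infty$ as $x\to0$. Theorem A bounds $S_\varepsilon$ and $E$ uniformly on the classical existence interval within $[0,T]$. For fixed $N$, distances stay bounded below and velocities stay bounded. So the solution extends to $[0,T]$.

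For $\alpha\ge1$ and $G=0$ we recall the argument of [CCMP]. Velocities are bounded by the maximum principle. Consider a maximal group of particles meeting at a first collision time. Put $X^2=\sum|x_i-x_j|^2$ and $A^2=\sum|v_i-v_j|^2$, summing over the group. Near that time, $|X'|\le A$ and $A'\le-cX^{-\alpha}A+C$ almost everywhere, with constants depending on the solution. Thus $\int X^{-\alpha}|X'|\,dt<\infty$, which contradicts $X\to0$.

For $\alpha<2$ we have
$$|(v-v')\cdot G|\le\tfrac12\phi|v-v'|^2+C(1+|v-v'|^2).$$
The energy identity of an absolutely continuous solution then gives $\mathcal D\in L^1$. Relations (3)–(5) follow from the chain rule.

(b) Independence gives $\mathbb E\|K_r*\nu_0\|_2^2\lesssim N^{-1}r^{-d}$ and $\mathbb ES_\varepsilon(\mu_0^N)\lesssim\varepsilon^\gamma$. With $\varepsilon=N^{-1/d}/8$,
$$\mathbb EF_\varepsilon(0)+\varepsilon^\gamma\lesssim\frac1N\int_\varepsilon^1r^{2-\alpha}\frac{dr}r+\varepsilon^\gamma\lesssim R_N .$$
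Since $E(0)=0$, Theorem A gives the estimate. The sampling error tends to zero by the law of large numbers.

For compactly supported $\rho_0$, [FG, Theorem 1] bounds $\mathbb E\|\nu_0\|_*$ by a constant times $N^{-1/2}$, $N^{-1/2}\log N$ or $N^{-1/d}$, for $d=1$, $d=2$ or $d\ge3$ respectively. The variance of $\|\nu_0\|_*$ is $O(1/N)$ by the Efron–Stein inequality. Hence $\mathbb E\|\nu_0\|_*^2\lesssim R_N$ when $\alpha>d$. ∎

### Proof of Corollary 2

Here $H_\varepsilon(0)=S_\varepsilon(\rho_0)\lesssim\varepsilon^\gamma$. Letting $\varepsilon\to0$ along a sequence in Theorem A gives $E=0$ and $\mu=\rho$ for almost every $t$. ∎

## 6. Proof of Theorem B

We find an arbitrarily early time at which $H_\varepsilon$ is small, and start Theorem A there. In this section $0<\gamma\le1$, and constants may also depend on $V$. The particles do not collide, and $|v_i(t)|\le V$ by the maximum principle.

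**Step 1: choice of scales.** The energies $\mathcal K_N(t)=\int|v|^2df_t^N$ are bounded and satisfy $\mathcal K_N'=-\mathcal D$. It suffices to prove the theorem along a further subsequence of any given subsequence. By Helly's theorem, we may assume that $\mathcal K_N\to\mathcal K$ pointwise, with $\mathcal K$ nonincreasing.

For small $\tau>0$, define $\eta$ and $r$ by
$$\eta=\mathcal K(0+)-\mathcal K(\tau)+\tau,\qquad r^{2-\gamma}=\tau\eta^{-1/2}.$$
Both tend to zero with $\tau$; for $r$, this follows from $\eta\ge\tau$. Since $\gamma\le1$,
$$\tau\le\eta^{1/2}r\le r^\gamma.\tag{31}$$

Write $X_N\preceq X$ if $\limsup_NX_N\le CX$ with $C$ independent of $\tau$. For each $\tau_1\in(0,\tau)$ we have $\lim_N\int_{\tau_1}^\tau\mathcal D\le\eta$, while $\int_0^{\tau_1}\mathcal D^{1/2}\le V\tau_1^{1/2}$. Hence there are times $t_N\in[\tau/2,\tau]$ such that
$$\int_0^\tau\mathcal D^{1/2}dt\preceq(\tau\eta)^{1/2},\qquad\mathcal D(t_N)\preceq\eta/\tau.\tag{32}$$

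**Step 2: the density stays close.** For fixed $\varepsilon$, the first term of $F_\varepsilon(0)$ is at most $C_\varepsilon\|\nu_0\|_*^2$, which tends to zero. We can therefore fix $\varepsilon=\varepsilon(\tau)$ such that $\limsup_NY(0)\le\tau$.

By (24) and Lemma 3, $[w]^2\lesssim[\bar v]^2+[u]^2\lesssim1+\mathcal D+Y$. Since $\int_0^\tau(1+\mathcal D)^{1/2}\lesssim\tau^{1/2}$, estimates (25) and (26) give
$$\sup_{t\le\tau}Y\preceq\tau,\qquad\sup_{t\le\tau}\|\nu_t\|_*\preceq\tau.\tag{33}$$

**Step 3: the momentum stays close at scale $r$.** Let $\Psi$ be a $C^1$ vector field with $|\Psi|\le1$ and $|\nabla\Psi|\le1/r$. By (30) and (6),
$$\iint\phi\,|\Psi(x)-\Psi(y)|^2d\mu\,d\mu\lesssim1+\int_0^1s^{\gamma-2}\min\Big(1,\frac{s^2}{r^2}\Big)\iint\Phi_s\,d\mu\,d\mu\,\frac{ds}s\lesssim r^{-2}(Y+r^\gamma).$$
By (31) and (33), this is $\preceq r^{\gamma-2}$, uniformly for $t\le\tau$.

Subtract (3) with $\psi=u\cdot\Psi$ from (4). The initial term tends to zero uniformly in $\Psi$, and the transport terms are $O(\tau/r)$. Cauchy–Schwarz and (32) bound the alignment term. Thus
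$$\sup_{t\le\tau}\,\sup_\Psi\Big|\int w\cdot\Psi\,d\mu_t\Big|\preceq\frac\tau r+\big(r^{\gamma-2}\tau\eta\big)^{1/2}\lesssim\eta^{1/2}.\tag{34}$$

**Step 4: the velocity fluctuations are small at time $t_N$.** In this step, $w$ and $\mu$ are evaluated at $t_N$. Each particle has moved at most $V\tau\le Vr$. Since $\|\mu_0^N-\rho_0\|_*\to0$ and $\rho_0\in W^{1,\infty}$,
$$\sup_x\mu_0^N\big(B(x,(2+V)r)\big)\preceq r^d,\qquad\|\Phi_r*\mu-\rho_0\|_\infty\preceq\frac\tau r+r .$$
As $w$ is bounded, the field $\Psi=\Phi_r*(w\mu)$ satisfies $\|\Psi\|_\infty+r\|\nabla\Psi\|_\infty\preceq1$.

Use the identity
$$\int|w|^2(\Phi_r*\mu)\,d\mu=\int w\cdot\Psi\,d\mu+\frac12\iint\Phi_r(x-y)|w(x)-w(y)|^2d\mu\,d\mu .$$
The first term on the right is $\preceq\eta^{1/2}$ by (34). For small $r$ we have $\Phi_r\lesssim r^{2-\gamma}\phi$. So the second term is at most a constant times
$$r^{2-\gamma}\mathcal D(t_N)+r^2\|\Phi_r*\mu\|_\infty\preceq\eta^{1/2}+r^2 .$$
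Consequently $\int|w|^2\rho_0\,d\mu\preceq\eta^{1/2}+r$.

To remove the weight $\rho_0$, use $1\le A\rho_0+(1-A\rho_0)_+$ with $A\ge1$. The last function has Lipschitz constant $O(A)$, and $\|\mu-\rho_0\|_*\preceq\tau$. With constants independent of $A$,
$$E(t_N)=\int|w|^2d\mu\preceq A(\eta^{1/2}+r)+\int(1-A\rho_0)_+\,\rho_0\,dx .$$
Letting $\tau\to0$ and then $A\to\infty$ gives
$$\lim_{\tau\to0}\limsup_{N\to\infty}E(t_N)=0 .$$

**Step 5: conclusion.** Apply Theorem A on $[t_N,T]$ and use (33):
$$\limsup_N\sup_{\tau\le t\le T}\big(E+\|\nu\|_*^2\big)\lesssim\limsup_NE(t_N)+\tau .$$
On $[0,\tau]$, the density is controlled by (33). Letting $\tau\to0$ proves the theorem. ∎

The restriction $\alpha\ge d+1$ enters through (31). We do not know whether non-monokinetic data can be allowed for $d<\alpha<d+1$.
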